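\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{definitions}[theorem]{Definitions}
\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\NN}{\mathbb N}
\newcommand{\A}{\mathcal A}\newcommand{\B}{\mathcal B}\newcommand{\C}{\mathcal C}
\newcommand{\E}{\mathcal E}\newcommand{\V}{\mathcal V}\newcommand{\M}{\mathfrak M}
\newcommand{\sR}{{}^*\RR}\newcommand{\db}{\bar\partial}
\newcommand{\Rae}{\RR_{\mathrm{an},\exp}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

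\title[Integrals with variable exponents]{O-minimality of integrals of products of globally subanalytic functions raised to variable powers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study integrals of $h\,e^g f_1^{s_1}\cdots f_k^{s_k}$ over globally subanalytic families, as functions of the parameters and of the real exponents together. The main theorem states that all these integrals, and their loci of convergence, are definable in one o-minimal structure. It applies to hypergeometric functions and to convergent Euclidean Feynman integrals, with all of their parameters varying. Further, we prove a preparation theorem for such integrals and a monomialization theorem for functions with expansions in several exponential scales.
\end{abstract}

\maketitle

\section{Introduction}

O-minimal structures are stable under first-order operations, but integration is not one of these. Only in special situations is a parameterized integral known to be definable in any o-minimal structure. The model case is that of globally subanalytic integrands. By Comte, Lion and Rolin \cite{CLR} and Cluckers and Miller \cite{CM}, integration then creates only logarithms, so that one stays inside $\Rae$.

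Many classical integrals depend on parameters in a second way, through exponents. This is so for Euler's integrals, for Mellin and Laplace transforms, and for Feynman integrals in variable dimension. When the exponents grow while the geometry degenerates, one meets divergent series, Stokes phenomena in the real direction, colliding saddle points, and resonances between exponents. Already the Gamma function is not definable in $\Rae$ \cite{DMM}. In this paper we show that the whole class is nevertheless tame, in any number of variables and with no bound or genericity condition on the exponents.

\subsection{The Main Results}

Throughout, \textbf{subanalytic} means globally subanalytic.

\begin{definition}
Let $A\subset\RR^n\times\RR^{n'}$ be subanalytic. An \textbf{Euler--Mellin integrand} on $A$ is a function
\[
f(x,y)=h(x,y)\,e^{g(x,y)}\prod_{j=1}^k f_j(x,y)^{s_j(x)}\prod_{l=1}^{k'}\log g_l(x,y),
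\]
where $h,g,f_j,g_l,s_j$ are real-valued and subanalytic, and $f_j,g_l>0$. Let $\operatorname{Int}(f)$ be the set of all $x$ such that $f(x,\cdot)$ is Lebesgue integrable over the fiber $A_x$, and let $I(f):\operatorname{Int}(f)\to\RR$ be the integral.
\end{definition}

In particular, the $s_j$ may be coordinates of $x$, ranging over all of $\RR$.

\begin{theorem}[O-minimality]\label{thm:main}
There is an o-minimal expansion of $\Rae$ in which $\operatorname{Int}(f)$ and $I(f)$ are definable for every Euler--Mellin integrand $f$.
\end{theorem}

Thus every family of sets obtained from these integrals by composition, inversion, limits and quantifiers has a uniformly bounded number of connected components. Taking quotients of the usual integral representations gives the following.

\begin{corollary}
The following are definable in one o-minimal structure, as functions of all the indicated variables:
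\begin{enumerate}
\item ${}_2F_1(a,b;c;z)$ for $c>b>0$ and $z<1$, and the incomplete Beta and Gamma functions for positive parameters;
\item Tricomi's function $U(a,b,z)$ for $a,z>0$;
\item the zeta functions $\int_{A_x}|f_1|^{s_1}\cdots|f_k|^{s_k}dy$, in $(x,s)$, where they converge;
\item Euclidean Feynman integrals in parametric form, in the dimension, propagator powers, masses and momenta, where they converge.
\end{enumerate}
\end{corollary}

One can allow neither complex exponents nor meromorphic continuation in the exponents, since $x^i$ oscillates and $\Gamma$ has infinitely many poles.

Theorem \ref{thm:main} will be deduced from a finiteness statement. Let $\E_n$ consist of the finite sums of functions
\begin{equation}\label{eq:E}
\RR^n\to\RR:x\mapsto\int_{[0,1]^{n'}}h(x,y)\prod_jf_j(x,y)^{s_j(x)}\,dy,
\end{equation}
where $n'\geq0$, and $h$, $f_j>0$ and $s_j$ are subanalytic on $\RR^n\times[0,1]^{n'}$ and analytic near this set.

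\begin{theorem}[Finiteness]\label{thm:finite}
A map $\RR^n\to\RR^n$ with components in $\E_n$ has finitely many nonsingular zeros.
\end{theorem}

\subsection{Some context}

Van den Dries \cite{vdD} asked whether parameterized integrals of definable functions are definable in a larger o-minimal structure, and singled out the case of $\Rae$. Theorem \ref{thm:main} gives a positive answer for Euler--Mellin integrands. We do not settle the question for arbitrary $\Rae$-definable integrands.

The Pfaffian closure \cite{Sp} contains antiderivatives, but gives no control of their dependence on parameters. Kaiser \cite{Ka} treated fixed algebraic exponents. The Gamma function is o-minimal by multisummability \cite{DS}, \cite{RSS}. The closest work is that of Cluckers, Comte, Rolin and Servi \cite{CCRS}. They construct a class, stable under integration, whose members depend meromorphically on one complex exponent; they do not obtain o-minimality in that exponent. Douglas, Grimm and Schlechter prove that Feynman amplitudes are definable in the masses and momenta, and raise the tameness of exponential integrals and hypergeometric functions as a problem \cite{DGS}. Borel summable examples are treated in \cite{GRV}, where integrals with Stokes phenomena are left open.

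\subsection{The $p$-adic analogue}

Over the $p$-adic numbers, variable exponents only produce geometric series, and the integrals are rational in the $p^{-s_j}$; see Denef \cite{De}. On the reals this corresponds to the case of bounded exponents, which is the easy Case 3 in Section \ref{s:prep}. The difficulties below come from large exponents.

\subsection{Our Method}

Let $\Lambda$ be a large parameter. For real $\Lambda$, exponentially small terms are hidden behind divergent series. Near $\arg\Lambda=\pi/2$ they have comparable size and can be separated. Theorem \ref{thm:prep} performs this separation for the integrals, at every scale, by induction on the number of exponents. The stability theorem of \cite{CM} starts the induction.

In Sections \ref{s:charts}--\ref{s:mono} we construct algebras of real functions which have such expansions in finitely many scales. Their nonzero elements have leading terms (Theorem \ref{thm:lead}) and can be monomialized (Theorem \ref{thm:mono}). Section \ref{s:proofs} places the integrals in these algebras, and concludes with theorems of Lion and Wilkie.

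The use of Phragm\'en--Lindel\"of arguments for quasianalyticity goes back to Ilyashenko \cite{Il}. The scheme of a flag of scales, with lateral expansions on nested domains and weighted estimates for almost holomorphic functions, is taken from the work \cite{OAI} on limit cycles; no result of that paper is used here. The primitive in Case 4 of Section \ref{s:prep} is the classical regularization of twisted cycles \cite{AK}, and Section \ref{s:mono} adapts the Tschirnhausen argument of \cite{BM}, \cite{RSW}.

\section{Frames and trees}

In this section we fix notation and define the objects by which integrals will be prepared.

\begin{notation}
We work in a $(2^{\aleph_0})^+$-saturated nonstandard extension. Write $u\lesssim v$ or $u=O(v)$ if $u$ is a finite multiple of $v$, and $u\ll v$ or $u=o(v)$ if it is an infinitesimal multiple. Write $u\asymp v$ if $u\lesssim v\lesssim u$, and $u\sim v$ if $u-v\ll v$. The letters $C,c,\epsilon$ denote positive standard constants.

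Our domains are countable intersections of standard sets, and functions on them are standard. By saturation, an estimate which holds at each point of such a domain holds with uniform constants on a standard set containing it. We call this \textbf{overspill}.
\end{notation}

\begin{definition}
Let $a\in\sR^n$, and let $d$ be the least dimension of a subanalytic set containing $a$. A \textbf{frame} at $a$ is a subanalytic, analytic embedding $\varphi:(0,\epsilon)^d\to\RR^n$ such that $a=\varphi(z)$ for an infinitesimal $z$. A function of $z$ is \textbf{prepared} if it is zero or has the form $z^\alpha W(z)$, with $\alpha\in\ZZ^d$ and $W$ a unit of $\RR\{z\}$.
\end{definition}

By Hironaka's rectilinearization theorem \cite{Hi}, \cite{BM}, any finitely many subanalytic functions are prepared in some frame at $a$. Preparing also their differences, we arrange that their exponents $\alpha$, together with $0$, are totally ordered componentwise. We refine frames in this way without mention. A relation $\lesssim$ or $\ll$ between such functions at $a$ then holds at all complex infinitesimal $z$, and an identity valid at $a$ holds identically.

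Fix prepared functions $s_0=1,s_1,\dots,s_k$.

\begin{definitions}
A \textbf{level} is a monomial $\Lambda=z^{-\alpha}$ with $\alpha\in\NN^d$. The \textbf{variables of} $\Lambda$ are the $z_l$ with $\alpha_l>0$. A prepared function $\gtrsim1$ also names the level given by its monomial. Let $\Omega_\Lambda$ be the set of complex $z$ such that all $|z_l|<\epsilon$, the variables of $\Lambda$ are nonzero with $\arg(1/z_l)>-\epsilon$, and $\arg\Lambda<\pi/2+\epsilon$. The other variables range over full discs.

A \textbf{factor} is a function $E=\prod_{j=0}^kf_j^{s_j}\prod_l(\log z_l)^{n_l}$ with $f_j$ positive and prepared. Its \textbf{phase} is $\Phi=\sum s_j\log f_j$. It is a \textbf{$\Lambda$-factor} if only variables of $\Lambda$ occur in the logarithms and in the monomials of the $f_j$, and
\[
\Phi/\Lambda\in\RR\{z\}+\textstyle\sum_l(z_l\log z_l)\,\RR\{z\}.
\]

A \textbf{tree} is a finite rooted tree in which each node carries a level $\Lambda$ and a smooth function $H:\Omega_\Lambda\to\CC$. A node whose parent has level $\Lambda^+$ also carries a $\Lambda^+$-factor, and $\Lambda/\Lambda^+$ is holomorphic at $0$. For the root, $\Lambda^+=\infty$ unless stated otherwise. We require:
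\begin{itemize}
\item[(T1)] All derivatives of $H$ are $O(e^{C|\Lambda|})$, and all derivatives of $\db H$ are $O(e^{C|\Lambda|-c|\Lambda^+|})$, with $C,c$ independent of the order.
\item[(T2)] Nodes of level $1$ have no children. If $\Lambda\neq1$, then for $\arg\Lambda>\pi/2-\epsilon$,
\[
H=\sum E'H'+O(e^{-c|\Lambda|}),
\]
the sum being over the children $H'$ of $H$, with their factors $E'$.
\end{itemize}
\end{definitions}

\begin{remark}\label{rmk:tree}
(a) Trees are preserved by substitutions $z_l=\tilde z^{\beta_l}W_l(\tilde z)$ with $\beta_l\geq0$ and $W_l$ a positive unit, where $\beta_l=0$ is allowed if $W_l(0)<\epsilon$. One expands the logarithms, and drops the children of nodes whose level becomes $1$. A root of level $\Lambda$ may also be multiplied by a convergent series, or by a $\Lambda$-factor $\prod W_j^{s_j}$ with units $W_j$.

(b) Call $z$ \textbf{lateral} if it is infinitesimal, $\arg(1/z_l)\geq-o(1)$ for the variables of $\Lambda$, and $\arg\Lambda=\pi/2+o(1)$. By overspill, it suffices to check (T2) at lateral points. At such points $\Lambda$-factors are bounded by $e^{o(|\Lambda|)}$. By induction from the leaves, so are nodes of level $\Lambda\neq1$.

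(c) Interpolation between (T1) and (T2) shows that (T2) may be differentiated.
\end{remark}

\begin{lemma}\label{lem:laplace}
Let $H(z,\zeta)$ be the root of a tree of level $\Lambda$, defined for $|\zeta|\leq\delta$, where $\zeta$ occurs neither in the levels nor in the $s_j$. Let $\sigma(z)\gtrsim\Lambda$ be prepared. Suppose that the sum $\Phi$ of the phases along any path from the root satisfies $|\partial\Phi/\partial\zeta|\leq|\sigma|/2$. Let $\chi$ be smooth, supported in $|\zeta|<\delta$, and equal to $1$ for $|\zeta|\leq\delta/2$. Then
\[
\mathcal L_\sigma H(z)=\int_0^\infty e^{-v}\chi(v/\sigma)H(z,v/\sigma)\,dv
\]
is the root of a tree of level $\Lambda$, with $\Lambda^+=\sigma$.
\end{lemma}

\begin{proof}
For a node $H'$ with accumulated phase $\Phi$, write $\Phi(z,\zeta)-\Phi(z,0)=\sigma\zeta\psi$. Then $\psi$ is meromorphic and bounded by $1/2$, hence holomorphic. Replace $H'$ by $\int_0^\infty e^{-v(1-\psi)}\chi H'\,dv$, where $\zeta=v/\sigma$, and replace its factor by $E'(z,0)$. Integration gives (T2). Differentiation in $z$ only produces powers of $v$, since $1/\sigma$ is holomorphic, and $v\gtrsim|\sigma|$ on the support of $\db\chi$. This gives (T1).
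\end{proof}

\section{Preparation of integrals}\label{s:prep}

Let $\V_j$ be the $\QQ$-span of $s_0,\dots,s_j$. Say that the exponents are \textbf{adapted at} $a$ if, for each $j$, either $s_1,\dots,s_j$ are finite at $a$, or $s_j$ is infinite and $s_j+\mu\asymp s_j\gtrsim\mu$ for all $\mu\in\V_{j-1}$. This can always be arranged: filter the span of the $s_j(a)$ by order of magnitude, choose a compatible basis, and replace the $f_j$ by products of their rational powers.

Let $\Lambda_0$ be the level of $\max_{j\leq k}|s_j|$. A tree of level $\Lambda_0$ is \textbf{global} if its root $H$ has the following properties.
\begin{itemize}
\item[(G1)] It continues holomorphically to all arguments of the variables of $\Lambda_0$, for $|z|<\epsilon$. On each bounded range of arguments it is $O(e^{C|\Lambda_0|})$.
\item[(G2)] For each translation $\M$ of $\log z$ by an element of $2\pi i\ZZ^d$, it is annihilated by a product of operators $\M-e^{2\pi i\mu}$ with $\mu\in\V_k$ and $\mu\ll\Lambda_0$.
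\end{itemize}
It suffices to check (G2) for generators, and (G2) is preserved by products. A holomorphic root can always be given a larger level, by making it its own only child.

\begin{theorem}[Preparation of integrals]\label{thm:prep}
Let $I(x)=\int_{A_x}\prod_{j=0}^kf_j^{s_j}dy$, with subanalytic data. Suppose that the $A_x$ are bounded, that $1/R\leq f_j\leq R$ for a subanalytic $R(x)$, and that the exponents are adapted at $a$. Then in some frame at $a$, off the zeros of the denominators, $I$ is a finite sum
\begin{equation}\label{eq:prep}
I=\sum EH/\Delta .
\end{equation}
Here each $E$ is a factor, each $H$ is the root of a global tree, and each $\Delta$ is a product of terms $1-e^{2\pi i\sigma}$, with $\sigma\in\V_k$ positive and infinite at $a$.
\end{theorem}

\begin{proof}
We use induction on $k$. For $k=0$, by \cite[Theorem 1.3]{CM}, $I$ is a polynomial in subanalytic functions and their logarithms. Preparing these gives \eqref{eq:prep} with convergent $H$.

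For $k>0$ put $F(x,t)=\int_{A_x\cap\{f_k\geq t\}}\prod_{j<k}f_j^{s_j}dy$. Then
\[
I=R^{-s_k}F(x,1/R)+s_k\int_{1/R}^Rt^{s_k}F(x,t)\,\frac{dt}t .
\]
Let $K$ be the field of values at $a$ of subanalytic functions; we identify its elements with such functions. Call an interval with endpoints in $K$ \textbf{good} if the integral of $t^{s_k}F\,dt/t$ over each subinterval with endpoints in $K$ has the form \eqref{eq:prep}. By saturation, it suffices to put each $t\in[1/R(a),R(a)]$ in a good interval. Let $S=\max_{j<k}|s_j|$.

\medskip\noindent\emph{Case 1: short intervals.}
Consider $t=\theta e^{\pm y}$, with $\theta\in K$ and $0\leq y\lesssim\min(1,S/|s_k|)$. If $S=|s_j|$, then $t^{s_k}=\theta^{s_k}(e^{\pm s_ky/s_j})^{s_j}$, and $e^{\pm s_ky/s_j}$ is subanalytic on this range. Absorbing it in $f_j$ leaves $\theta^{s_k}$ times an integral with $k-1$ exponents. So such intervals are good. They cover the points of $K$.

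\medskip
Now let $t\notin K$. Apply the induction hypothesis to $F$ at $(a,t)$, and call the frame variables $\tilde z_l$. The subanalytic preparation theorem (\cite{LR}; see \cite[Theorem 2.4, Lemma 2.6]{CM}) gives a center $\theta$, which is $0$ or $\asymp t$, such that with $y=|t-\theta|$,
\begin{equation}\label{eq:annulus}
\tilde z_l=m_l(z)\,y^{\alpha_l}\,W_l\bigl(z,(y_-/y)^{1/p},(y/y_+)^{1/p}\bigr).
\end{equation}
Here $z$ is a frame at $a$, $p\alpha_l\in\ZZ$, and $m_l,y_\pm\in K$. If $y$ is comparable to an element of $K$, move the center by a standard multiple of that element, and take $y_-=0$. We may thus assume that $y_-\ll y\ll y_+$, that the $W_l$ are convergent units, and that $\theta=0$ or $y\ll\theta$. If $\theta\neq0$, replace $y$ by $|\log(t/\theta)|$; this preserves \eqref{eq:annulus}, with $y_+\leq1$. Shrink the annulus so that all $\tilde z_l$ are infinitesimal for $y_-\ll y\ll y_+$.

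We work in the annulus $My_-\leq|y|\leq y_+/M$, with $M$ large and standard, and integrate over intervals on which the representation of $F$ is valid. Apart from its denominator, each term of $F$ is a sum of products of a factor in $z$ with
\[
y^\mu(\log y)^n\,h(z,y),\qquad\mu\in\V_{k-1}.
\]
Here $h$ is the product of a root, of powers $W^{s_j}$ of units ($j<k$), and of a convergent series. It is holomorphic on the universal cover of the annulus, is $O(e^{C|S|})$ for bounded arguments, and satisfies (G2), also in $y^{1/p}$. By Remark \ref{rmk:tree}(a), for $y_0\in K$ in the annulus, $h(z,y_0(1+\zeta))$ is the root of a tree of level $S$ for $|\zeta|\leq\delta$. The constants $C$ and $\delta$ do not depend on $y_0$, and remain valid when $M$ is increased.

\medskip\noindent\emph{Case 2: $\theta\neq0$.}
Put $u=|s_k|y$. By Case 1 we may assume that $S\ll s_k$, and that we integrate over $[u_0,u_1]$ with $u_0\geq M'S$, for a large standard $M'$. We must treat
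\[
J=\int_{u_0}^{u_1}e^{\mp u}f\,\frac{du}u,\qquad f=(u/u_0)^\mu\log^n(u/u_0)\,h .
\]
Integration along a segment in $\log u$ gives (G1). Suppose that a polynomial $Q(\M)$ in the monodromy of $u^{1/p}$ annihilates $f$. Then $(\M-1)Q(\M)$, acting on either endpoint, annihilates $J$. Since $\mu\ll s_k$, (G2) follows.

To construct the tree, let $\chi_1$ be a cutoff equal to $1$ on $[0,2]$ and to $0$ beyond $3$. For $\iota=0,1$ let $N_\iota$ be the integral of $e^{\mp u}f\chi_1(|u/u_1|)\,du/u$ over the following path: from $u_\iota$ along a circle to the ray on which $e^{\mp u}$ decays (of argument $0$ or $\pi$), and then outwards along this ray. By Cauchy's theorem $J=N_0-N_1$. We give $J$ the level $u_1$, with children $N_0$ and $-N_1$ of levels $u_0$ and $u_1$.

At $|u|=r|u_\iota|$ on the ray, the integrand is $O(\exp(-r|u_\iota|/2+C|u_\iota|))$. For fixed $u/u_\iota$, $f$ is holomorphic in the variables outside $u_\iota$, also where they vanish. Differentiation produces only powers of $r$ and $|u_\iota|$, and $\db$ acts only on the cutoff. Hence (T1) holds.

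Let $u_\iota$ be infinite, and let $z$ be lateral for it. Along the circle, at angle $\vartheta$ from $u_\iota$, the function $e^{\mp(u-u_\iota)}$ is $O(e^{-c\vartheta|u_\iota|})$. For $M'$ large, this beats $e^{C|S|}$ as soon as $\vartheta\geq\delta/4$. So, with an error $O(e^{-c|u_\iota|})$, we may replace the path by $u=u_\iota\pm v$, cut off as in Lemma \ref{lem:laplace}. This writes $N_\iota$ as a sum of terms
\[
\pm e^{\mp u_\iota}(u_\iota/u_0)^\mu\log^q(u_\iota/u_0)\cdot u_\iota^{-1}\,\mathcal L_{\pm u_\iota}h_q ,
\]
with roots $h_q(z,\zeta)$ of level $S$. The functions in front are sums of $u_\iota$-factors times convergent series, because $\mu\lesssim u_0$. The phases in the tree of $h_q$ have $\zeta$-derivatives at most $C|S|\leq|u_\iota|/2$. Lemma \ref{lem:laplace} therefore completes the tree.

\medskip
When $\theta=0$ we must integrate $t^\sigma(\log t)^nh\,dt/t$, where $\sigma=s_k+\mu$.

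\medskip\noindent\emph{Case 3: $\theta=0$ and $s_k$ is finite.}
Now $h$ is a convergent series. Split it into a series in $(t/y_+)^{1/p}$ and a series in $(y_-/t)^{1/p}$, and integrate termwise. The divisors $\sigma+j/p$ are bounded away from $0$, except for at most one $j$. For that $j$ the divisor is prepared and the primitive is elementary. The result is a sum of factors times convergent series.

\medskip\noindent\emph{Case 4: $\theta=0$ and $s_k$ is infinite.}
Then $\sigma\asymp s_k$. Inverting $t$ if necessary, assume $\sigma>0$. Let $\M$ be translation of $\log t$ by $2\pi ip$. The function $f=t^\sigma(\log t)^nh$ is annihilated by a monic polynomial $Q(\M)=\sum_{l\leq N}Q_l\M^l$, whose roots have the form $e^{2\pi i(p\sigma+\mu')}$ with $\mu'\in\V_k$ and $\mu'\ll\sigma$. Hence
\[
-\sum_lQ_l\int_0^{2\pi ipl}f(te^\zeta)\,d\zeta
\]
is a primitive of $Q(1)f\,dt/t$. We put $Q(1)$ into $\Delta$. At an endpoint $t_0$, this primitive is a combination, with coefficients $t_0^\sigma(\log t_0)^{n-q}$, of the functions
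\[
H_q=\sum_lQ_l\int_0^{2\pi ipl}e^{\sigma\zeta}\zeta^q\,h(z,t_0e^\zeta)\,d\zeta .
\]
These satisfy (G1) and (G2), hence also (T1).

Let $z$ be lateral for $\sigma$. We claim that if $M$ is large, then
\begin{equation}\label{eq:rot}
|h(z,t_0e^\zeta)|\leq\exp\bigl(|\sigma|(\tfrac12\Im\zeta+o(1))\bigr)\qquad(\Im\zeta\geq0,\ |\zeta|\leq2\pi pN).
\end{equation}
This is clear if $S\ll\sigma$. Otherwise consider a half-disc $|\zeta|\leq R_1$, $\Im\zeta\geq0$, which lies over the annulus for $M$ large. On its diameter, $|h|\leq e^{o(|\sigma|)}$ by Remark \ref{rmk:tree}(b). On the half-disc, $|h|\leq e^{C|\sigma|}$ with $C$ independent of $R_1$. Indeed, this holds on a fixed number of sheets, and the recurrence (G2) for $h$ has coefficients bounded by $e^{o(|\sigma|)}$. For $R_1$ large, the two-constants theorem gives \eqref{eq:rot}.

For $l<N$ we have $Q_l=O(e^{-c|\sigma|})$. So \eqref{eq:rot} and Cauchy's theorem give
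\[
H_q=-\sigma^{-1}\mathcal L_{-\sigma}\bigl(\zeta^qh(z,t_0e^\zeta)\bigr)+O(e^{-c|\sigma|}).
\]
It remains to check the hypothesis of Lemma \ref{lem:laplace}. By \eqref{eq:annulus}, an accumulated phase has the form $\mu''\log t+\sum_{j<k}s_j\log W_j$ plus a function of $z$, with units $W_j$. It is $O(S)$ on an infinitely long range of $\log t$, so $\mu''\ll\sigma$. Moreover $t\,\partial_t\log W_j$ is as small as we wish for $M$ large. The lemma thus applies.
\end{proof}

\section{Charts and arcs}\label{s:charts}

This section and the next three do not involve integrals. We describe spaces carrying functions $X_1\gg\dots\gg X_m\gg1$, called \textbf{scales}, and algebras of functions with expansions in the $e^{-X_j}$. Vectors in $\RR^m$ are ordered lexicographically.

\begin{definition}
A \textbf{flag} consists of a partition of $\{1,\dots,m\}$ into \textbf{free} and \textbf{dependent} indices, with $m$ free, of vectors $c_j\in\RR^m$ supported in $\{j+1,\dots,m\}$, and of numbers $\nu_j\in\RR$. We regard $m+1$ as dependent, with $c_{m+1}=0$, and require:
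\begin{enumerate}
\item $\nu_j=0$ for dependent $j$, and the pairs $(c_j,\nu_j)$ strictly decrease.
\item If $j$ is free, and $l<j<k$ are the nearest dependent indices, then $c_j=c_k+\theta_j(c_l-c_k)$ with $\theta_j\in[0,1]$. If there is no such $l$, then $c_j=c_k$ and $\theta_j=0$.
\end{enumerate}
When $l$ exists we write $G_j=(c_l-c_k)\cdot X$.
\end{definition}

We use coordinates $P_j$ for $j$ free, and $w=(w_1,\dots,w_r)$. Put $P_j=0$ for dependent $j$, and put $\tau=\Im P_m/\nu_m$. \textbf{Stage} $i$ has the coordinates $w$ and $P_j$, $j\geq i$. Derivatives with respect to these are taken in the real directions.

\begin{definitions}
Suppose that at each stage $i\leq m+1$ we are given functions $b_j^{(i)}$, zero for free $j$. Put $X_{m+1}=1$ and
\[
X_j^{(i)}=\exp\bigl(c_j\cdot X^{(i)}+P_j+b_j^{(i)}\bigr)\qquad(j\geq i-1).
\]
The argument of $X_j$ is the imaginary part of this exponent. We omit the superscript when only sizes and arguments matter. Let $\rho_j=X_j/X_{j+1}$. Let $\gamma_j$ and $\kappa_j$ be the derivatives of $\log\rho_j$ and $\log X_j$ in the direction $\nu=\sum\nu_l\,\partial/\partial P_l$, and let $\lambda_j=|\rho_j/\gamma_j|$.

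Let $D_{m+1}$ be the set of complex infinitesimal $w$. Given $D_{i+1}$, let $\tilde D_i=D_{i+1}$ if $i$ is dependent. If $i$ is free, let $\tilde D_i$ consist of the pairs $(P_i,v)$ with $v\in D_{i+1}$ such that:
\begin{itemize}
\item[(D1)] $\Im P_i=\tau(\nu_i+o(1))$; for $i=m$, also $0\leq\tau\lesssim1$ and $\Im w=o(\tau)$.
\item[(D2)] $\Re(P_i-P_{i+1})$ is positive infinite if $c_i=c_{i+1}$, and so is $-\Re P_i$ if $\theta_i=1$.
\item[(D3)] $P_i\ll\Re G_i$, if $G_i$ exists and involves only $X_{i+1},\dots,X_m$.
\end{itemize}
With $X=X^{(i+1)}$, put
\begin{align*}
D_i&=\{v\in\tilde D_i:\ 0\leq\arg X_i<\pi/2,\ \ \Re X_i\gg\Re X_{i+1}+\log|X_i|\},\\
L_i&=\{v\in D_i:\ \cos\arg X_i\ll\tau\},\\
Z_i^\epsilon&=\{v\in\tilde D_i:\ \arg X_i\geq\pi/2-\epsilon\tau\}.
\end{align*}
For $v\in L_i$, let $\pi_i(v)$ be the point of stage $i+1$ with the same $w$ such that $X_j^{(i+1)}(\pi_iv)=X_j^{(i)}(v)$ for all free $j>i$. Let $\xi_i=X_i^{(i)}$ if $i$ is free, and $\xi_i=X_i^{(i+1)}\circ\pi_i$ otherwise.
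\end{definitions}

\begin{definitions}
A smooth function is \textbf{$i$-moderate} if each of its derivatives is $O(e^{C\Re X_i})$. A function is \textbf{$i$-flat} if it is $O(e^{-N\Re X_i})$ for all standard $N$; for $i=m+1$ this shall mean $O(e^{-c\Re X_m})$. Starting from $\C_{m+1}=\CC\{w\}$ and $\A_{m+1}=\RR\{w\}$, we make the following definitions by descending induction.
\begin{enumerate}
\item An \textbf{expansion} of $f$ on $L_i$ is a family $f_a\in\C_{i+1}$, indexed by real \textbf{exponents} $a$ with finitely many below each bound, such that for all $N$,
\[
f=\sum_{a\leq N}e^{-a\xi_i}f_a\circ\pi_i+O(e^{-N\Re X_i})\quad\text{on }L_i.
\]
\item For $i\geq2$, $\C_i$ consists of the functions $f$ of stage $i$ which have an expansion on $L_i$ and satisfy the following on some $Z_{i-1}^\epsilon$: $f$ is $i$-moderate, and each derivative of $\db f$ is $O(\exp(-c\lambda_{i-1}\Re X_i))$.
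\item $\A_i$ consists of the $i$-moderate functions $f$ on $D_i$ which are real at real points, have an expansion on $L_i$, and are such that all derivatives of $\db f$ are $i$-flat. For $i=1$ we require $\db f=0$.
\item A \textbf{residue} of $f\in\A_i$ is a $g\in\A_{i+1}\cap\C_{i+1}$ such that $f-g\circ\pi_i$ has an expansion with positive exponents, and each derivative of $f-g$ is $(i+1)$-flat on $D_i$ and $O(e^{-c\Re X_i})$ on $L_i$.
\end{enumerate}
A \textbf{tower} is a sequence $F^{(1)},\dots,F^{(m+1)}$ of successive residues. Its \textbf{limit} is $F^\circ=F^{(m+1)}$. A \textbf{chart} is a flag together with functions $b_j^{(i)}$ which form a tower for each $j$. We write $\A=\A_1$, and $U$ for the set of real points of $D_1$.
\end{definitions}

For a tower, $F^{(i)}-F^{(j+1)}$ is $(j+1)$-flat with all derivatives when $i\leq j$. Hence $\partial F^{(i)}/\partial P_j$ is $(j+1)$-flat, and the derivatives of $F^{(i)}$ in $w$ are infinitely close to those of $F^\circ$. Also, $\pi_i$ differs from the coordinate projection by $O(e^{-c\Re X_i})$, with all derivatives.

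\begin{remark}\label{rmk:flag}
Let $X_1\gg\dots\gg X_m\gg1$ be positive numbers. Suppose that for certain indices, to be called dependent, $\log X_j-c_j\cdot X$ is finite. For the other indices, let $\theta_j$ be the standard part of $\log(X_j/X_k)/\log(X_l/X_k)$, and put $P_j=\log X_j-c_j\cdot X$. If $\theta_j>0$, then $G_j\lesssim\log X_j$, so $c_j$ has the required support. Choosing the $\nu_j$ in the required order, we get a flag, and (D2) and (D3) hold.
\end{remark}

The \textbf{arc} through $v\in\tilde D_i$ is the curve $\Gamma$ given by $P(t)=P^0+P^1t$ and $w(t)=(w^0+w^1t)e^{-t}$, with real coefficients chosen so that $\Gamma(\sqrt{-1}\,\tau)=v$. If $\tau=0$, take $P^1=\nu$ and $w^1=0$. For $\Re t\geq-O(1)$ and $0\leq\Im t\lesssim1$, it satisfies (D1), and its velocity is infinitely close to $\nu$. Primes denote derivatives along arcs.

\begin{lemma}\label{lem:geom}
Let $j\geq i$. The following hold on $\tilde D_i$.

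{\rm(a)} $(\log\rho_j)'\sim\gamma_j$. If $c_j=c_{j+1}$, then $\gamma_j\sim\nu_j-\nu_{j+1}$. Otherwise $\gamma_j\sim cX_n'$ and $\log|\rho_j|\asymp\Re X_n$, where $n$ is the first place at which $c_j$ and $c_{j+1}$ differ. In both cases $1\lesssim\gamma_j\ll|\rho_j|^{1/4}$.

{\rm(b)} If $\arg X_j$ is finite, then $\gamma_j$ and $|X_j|$ are $\sim$ to their positive values at the foot of the vertical segment of the arc. Moreover $\arg\rho_j\sim\tau\gamma_j$ and $\kappa_j\lesssim\log^2|X_j|$.

{\rm(c)} If $\arg X_j\leq\pi/2$, then $\cos\arg X_{j+1}\asymp\cos\arg X_j+\tau\gamma_j$. The inequalities defining $D_j$ hold if $\cos\arg X_j\gtrsim\tau\gamma_j|\rho_j|^{-1/2}$.
\end{lemma}

\begin{proof}
Use descending induction on $j$. We have
\[
(\log\rho_j)'=(c_j-c_{j+1})\cdot X'+\nu_j-\nu_{j+1}+o(1).
\]
For $n>j$, the induction hypothesis gives $X_n'\gg X_{n+1}'$, $\Im X_n\asymp\tau|X_n'|$, and $X_n'\lesssim|X_n|^2=e^{o(\Re X_n)}$. If $c_j\neq c_{j+1}$, then $P_j$ and $P_{j+1}$ are $\ll\Re X_n$, by (D3) or by the definition of $D_{j+1}$. This proves (a). If $\arg X_j$ is finite, then so is $\Im X_n$ for each $n$ in the support of $c_j$. These $X_n$ then have infinitesimal arguments, and are constant up to $\sim$ on the vertical segment. Integration along the segment gives (b), and (c) follows.
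\end{proof}

Iterating (a), we see that $\gamma_j$ is $\sim$ to a constant times a product of scales whose logarithmic derivatives are $\ll\gamma_j$. In particular, $\lambda_j$ increases along the real part of an arc, up to a bounded factor.

\begin{lemma}\label{lem:arc}
Let $j\in\{i,i+1\}$ with $j\leq m$. Let $v\in\tilde D_i$, with $v\in D_i$ if $j=i$. Start at a real $t$ with $X_j(t)\gtrsim|X_j(v)|$, and move upwards. The arc through $v$ stays in $\tilde D_i$, and in $D_i$ if $j=i$, as long as
\[
\Re X_j\gtrsim\Re X_j(v)\quad\text{and}\quad\pi/2-\arg X_j\geq c\,\tau\sum_{n\geq j}|\gamma_n||\rho_n|^{-1/2}.
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:geom}(c), only (D3) needs proof. The $P_l$ change by $O(1+|t|)$, and $1+|t|\lesssim\log|X_n|\ll\Re X_n$. So it suffices to show that $\Re X_n\gtrsim\Re X_n(v)$ for $n>j$. This is clear if $\kappa_n\ll\kappa_j$, since $\arg X_n$ is then infinitesimal. Otherwise put $\rho=X_j/X_n$ and $\psi=|X_n(\kappa_j-\kappa_n)/\kappa_j|$. Then
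\[
\Re X_n\asymp\Re X_j/|\rho|+\psi,
\]
and $\psi$ increases with $\Re t$ up to a bounded factor. This settles the case $|\rho|\lesssim|\rho(v)|$. In the remaining case, integrating along the real axis,
\[
1\lesssim\int_0^{\Re t}(\kappa_j-\kappa_n)\lesssim\psi(t)\int_0^{\Re t}X_n'/X_n^2\lesssim\psi(t)/|X_n(v)|.\qedhere
\]
\end{proof}

Let $\partial_k$ denote differentiation in $w_k$ with the other $w_l$ and the free \emph{scales} held fixed.

\begin{lemma}\label{lem:alg}
The sets $\A_i$ and $\C_i$ are algebras, stable under the $\partial_k$. They contain $e^{aX_j}$ for $a\in\RR$ and $j\geq i$, and $X_j$ for dependent $j\geq i-1$. Towers are stable under sums, products, the $\partial_k$, and analytic substitution near their value $F^\circ(0)$. These operations commute with taking limits.
\end{lemma}

\begin{proof}
Expansions may be differentiated, by interpolation. Indeed, $L_i$ contains balls of radius $e^{-\Re X_i}$, and the derivatives of the remainders are $O(e^{C\Re X_i})$ with $C$ independent of $N$.

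Now use descending induction on $i$. A power series in functions with positive exponents has an expansion, since each exponent receives finitely many contributions. The differences $X_j^{(i)}-X_j^{(i+1)}\circ\pi_i$ for $j>i$, and $X_i^{(i)}-\xi_i$, vanish for free indices. For dependent indices they have positive exponents, by descending induction on $j$. The $\partial_k$ commute with $\pi_i$ up to flat terms, and $\partial_k\xi_i$ is either $0$ or, up to flat terms, comes from $\C_{i+1}$. Finally, $\partial_k-\partial/\partial w_k$ is a combination of the $\partial/\partial P_j$ with $(j+1)$-moderate coefficients, so it does not affect limits.
\end{proof}

\section{Leading terms}

In this section we show that expansions on the thin sets $L_i$ control the values at real points.

We extend functions on arcs to $\Im t<0$ by reflection. Suppose that $W$ is defined on such a region and $\db W=O(1/X_m)$. The Cauchy transform of $\db W$ is then $O(1)$, since the region has finite height and $|X_m|\geq e^{c\Re t}$. So the maximum principle holds for $W$, up to $O(1)$.

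\begin{lemma}\label{lem:PL}
Let $u$ be $i$-moderate on $D_i$ and real at real points, with $\db u$ $i$-flat.

{\rm(a)} If $u=O(e^{-b\Re X_i})$ on $L_i$, then $u=O(e^{-b'\Re X_i})$ on $D_i$ for all $b'<b$.

{\rm(b)} Suppose that $u=O(e^{C\Re X_{i+1}})$ on $L_i$. If $i$ is free, suppose also that $\partial u/\partial P_i=O(e^{-c\Re X_i})$ on $D_i$. Then $u=O(e^{C'\Re X_{i+1}})$ on $D_i$.
\end{lemma}

\begin{proof}
By overspill, the bound on $L_i$ holds for $\pi/2-\arg X_i\leq\epsilon\tau$. Let $v$ be any other point of $D_i$.

(a) Let $K$ be large and standard, $R=|X_i(v)|/K$, and $R'=\Re X_i(v)/K$. On the arc through $v$ consider the region
\[
|X_i|\geq R,\qquad\Re X_i\geq R',\qquad\pi/2-|\arg X_i|\geq\epsilon|\tau|,
\]
which is available by Lemma \ref{lem:arc}. For $C_1$ large and independent of $K$, the function
\[
W=u\exp(bX_i-C_1R^2/X_i-C_1R')
\]
is $O(1)$ on the boundary, and $O(e^{C\Re X_i})$ inside. The function $B=X_ie^{\epsilon t/2}$ satisfies $\Re B\gtrsim e^{\epsilon\Re t/2}\Re X_i$. Apply the maximum principle to $We^{-\eta B}$ and let $\eta\to0$. We get $W(v)=O(1)$. Since $K$ is arbitrary, this proves (a).

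(b) First let $i$ be dependent, or $c_i\neq c_{i+1}$. Then $\log X_i\sim c_i\cdot X\gtrsim G_n$ for all free $n\geq i$. These $G_n$ have infinitesimal arguments while $\arg X_i$ is finite. They change by bounded factors when $|X_i|$ is lowered to $R=|X_i(v)|^{1/2}$. So the above region is available with this $R$ and with $R'=0$. The same argument, with $W=u\exp(-CX_{i+1}-C_1R^2/X_i)$, gives the bound.

Now let $i$ be free with $c_i=c_{i+1}$. By (a), $u=O(e^{\Re X_i})$. Lower $\Re P_i$ until $|\rho_i|=K$, where $K$ is any smaller infinite number. We stay in $D_i$, and $u$ changes by $O(1)$. Thus $u(v)=O(e^{2K\Re X_{i+1}})$ for all infinite $K$, hence for some finite $K$.
\end{proof}

\begin{proposition}\label{prop:res}
Let $u\in\A_i$ have an expansion without negative exponents, with coefficient $u_0$ at the exponent $0$.

{\rm(a)} $u$ has a residue $g$ which equals $u_0$ on some $Z_i^\epsilon$.

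{\rm(b)} If $i<m$ and $g$ is $(i+1)$-flat on $D_{i+1}$, then $u_0$ is $i$-flat on $L_i$.

{\rm(c)} If $i=1$ and $u$ is $1$-flat on $D_1$, then $u=0$.
\end{proposition}

\begin{proof}
(a) On $L_i$, all derivatives of $u-u_0$ are $O(e^{-c\Re X_i})$. If $i$ is free, Lemma \ref{lem:PL}(a) therefore shows that all derivatives of $\partial u/\partial P_i$ are $O(e^{-c\Re X_i})$ on $D_i$.

If $i=m$, keep $w$ fixed, increase $\Re P_m$ without bound, and then move into $L_m$. This gives $u=u_0(w)+O(e^{-c\Re X_m})$ on $D_m$, with all derivatives. So $u_0$ is real and is a residue.

Let $i<m$. By Lemma \ref{lem:PL}(b), applied to each derivative, $u$ is $(i+1)$-moderate. By overspill and interpolation, all derivatives of $u-u_0$ are $O(e^{-c\Re X_i})$ on $D_i\cap Z_i^{\epsilon}$, for one $\epsilon$. Let $\chi$ be a smooth function of $(\pi/2-\arg X_i)/\tau$, equal to $1$ above $\epsilon$ and to $0$ below $\epsilon/2$. On $\tilde D_i$ put
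\begin{equation}\label{eq:glue}
\hat u=\chi u+(1-\chi)u_0 .
\end{equation}
This is $(i+1)$-moderate. On the support of $\chi$, the derivatives of $\db\hat u$ and of $\partial\hat u/\partial P_i$ are $O(e^{-c\Re X_i})$. There $\Re X_i\gtrsim\omega:=\lambda_i\Re X_{i+1}$, by Lemma \ref{lem:geom}(c). Hence $\db\hat u=O(e^{-c\omega})$ on all of $\tilde D_i$, with all derivatives.

If $i$ is dependent, take $g=\hat u$. If $i$ is free, substitute for $P_i$ the linear form
\begin{equation}\label{eq:Pstar}
P^*=\begin{cases}\nu_iP_m/\nu_m&\text{if }c_i\neq c_{i+1},\\
P_{i+1}+(\nu_i-\nu_{i+1})P_m/\nu_m&\text{if }c_i=c_{i+1},\ \theta_i<1,\\
\nu_iP_{i+1}/\nu_{i+1}&\text{if }c_i=c_{i+1},\ \theta_i=1,\end{cases}
\end{equation}
which satisfies (D1)--(D3). Integration in $P_i$ shows that $\hat u-g$ is $(i+1)$-flat, with all derivatives. So $g$ is a residue.

(b) Write $Y=X_i$ and $X=X_{i+1}$. Compute the scales from the functions $\hat b_j$ obtained by gluing $b_j^{(i)}$ and $b_j^{(i+1)}$ as in \eqref{eq:glue}. Then $\db\log X_j=O(e^{-c\omega})$. Put $h=\hat ue^{-CX}$, so that $|h|\leq1$ and $\db h=O(e^{-c\omega})$. Fix $v\in L_i$ and its arc.

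For each standard $N$ we have $|h|\leq e^{-NX}$ on one of the countably many standard sets which define the real points of $\tilde D_i$. By transfer, the same holds for $N\in{}^*\NN$, on a set of nonstandard index. As $t\to+\infty$ the arc enters all such sets, because $w\to0$, the quantities in (D2) grow linearly, and the scales and their ratios grow at least exponentially. Hence $he^{\mu X}$ is (internally) bounded on the real axis for \emph{every} $\mu\in\sR$.

We shall use the following principle, where $T$ is one of the functions
\[
\tilde X=X\exp\Bigl(-\sum_{n>i}\rho_n^{-1/2}\Bigr),\qquad X^2,\qquad Y^\delta .
\]
Given $t_0$, let $\Omega$ be the region $|T|\geq R=|T(t_0)|/2$, $\Re T\geq R'=\Re T(t_0)/2$, $|\arg T|<\pi/2$. Suppose that $\mu\Re T\leq c_0\omega$ and $\log(2+\mu|T|)\ll\omega$ on $\Omega$, with $c_0$ small, and that $he^{\mu T}$ is bounded on the real axis. Then
\begin{equation}\label{eq:watson}
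h(t_0)=O\bigl(\exp(-\mu\Re T(t_0)/4)\bigr).
\end{equation}
Indeed, $W=h\exp(\mu(T-R^2/T-R'))$ is $O(1)$ on $\partial\Omega$, has exponential type in $T$, and satisfies $\db W=O(e^{-c\omega/2})$. The barriers $\exp(-\eta(e^{\mp\pi\sqrt{-1}/4}T)^{3/2})$ show that $W$ is bounded on each half of $\Omega$. The barrier $\exp(-\eta T^{1/2})$ then gives $W=O(1)$. In each application below, $\Omega$ is available by Lemma \ref{lem:arc} with $j=i+1$.

Suppose first that $\gamma_i\lesssim\kappa_{i+1}$. Take $T=\tilde X$, and let $t_0$ correspond to $v$. On $\Omega$, $\arg Y$ is finite and $\lambda_i\gtrsim\lambda_i(v)$, so we may take $\mu=c\lambda_i(v)$. Since $\Re T(v)\asymp|X|\tau\gamma_i$, we get $h(v)=O(e^{-c|Y|\tau})$.

Suppose next that $\gamma_i\gg\kappa_{i+1}$, and let $n$ be as in Lemma \ref{lem:geom}(a). For large real $t$ we have $\log Y\asymp X_n\gg\log X$. We apply \eqref{eq:watson} three times.
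\begin{enumerate}
\item Take $T=\tilde X$ and $t_0$ real and large. On $\Omega$ we have $\log\lambda_i\asymp\Re X_n\gg\log|X|$. This is clear if $\arg X_n\leq1$; otherwise $\kappa_n\asymp\kappa_{i+1}$, so $\log|X|\asymp\log|X_n|\ll\Re X_n$. We may thus take $\mu=X(t_0)^2$. Hence $h=O(e^{-cX^3})$ for large real $t$.
\item Take $T=X^2$ and $t_0$ real and large. Now $\Re X_n\asymp|X_n|\gtrsim X_n(t_0)$ on $\Omega$. We may take $\mu=Y(t_0)^{2\delta}$ for a small standard $\delta>0$. Hence $h=O(\exp(-Y^{2\delta}))$ for large real $t$.
\item Take $T=Y^\delta$, with $t_0$ corresponding to $v$. On $\Omega$ we have $\omega\asymp|Y/\gamma_i|$, so we may take $\mu=c|Y^{1-\delta}/\gamma_i|(v)$. Since $\tau\gamma_i\asymp1$ at $v$, we again get $h(v)=O(e^{-c|Y|\tau})$.
\end{enumerate}
On $L_i$ we have $\hat u=u_0$ and $\Re X\ll\Re Y\ll|Y|\tau$. This proves (b).

(c) Here all functions are holomorphic. So \eqref{eq:watson} applies to $h=u$, $X=X_1$ and $T=\tilde X$, with $\mu$ arbitrarily large.
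\end{proof}

\begin{theorem}[Leading terms]\label{thm:lead}
Each nonzero $F\in\A$ has the form $e^{-\alpha\cdot X}F_1$, where $\alpha\in\RR^m$ and $F_1$ begins a tower with nonzero limit.
\end{theorem}

\begin{proof}
We show by descending induction that each $f\in\A_i$ is either $i$-flat on $D_i$, or has the stated form from stage $i$ on. Let $a$ be the least exponent in an expansion of $f$, and let $g$ be the residue of $e^{aX_i}f$ given by Proposition \ref{prop:res}(a). If $g$ is not flat (not zero, when $i=m$), we conclude by induction. Otherwise, by Proposition \ref{prop:res}(b), the term of exponent $a$ can be deleted from the expansion, and we repeat. If every term is eventually deleted, then $f$ is $i$-flat on $L_i$, hence on $D_i$ by Lemma \ref{lem:PL}(a). For $i=1$ this forces $f=0$.
\end{proof}

Moving in the direction $\nu$ with $w$ fixed, $F_1$ tends to $F_1^\circ(w)$. So $\alpha$ is unique, and we call it the \textbf{valuation} of $F$. The element $F$ is bounded on $U$ exactly when $\alpha\geq0$, and it then begins a tower. The proof also shows that an element of $\A_i$ which is flat at real points is flat on $D_i$. Hence
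\begin{equation}\label{eq:unique}
\text{two towers of $F$ agree at each stage $i\leq m$, up to $i$-flat functions.}
\end{equation}
The \textbf{order} of $F$ is the order of $F_1^\circ$ at $0$. We call $F$ \textbf{normal} if its order is $0$. Normal elements are invertible in $\A$.

\section{Coordinate transforms}

A \textbf{refinement} of a chart at a point $p\in U$ is a composition of three kinds of operations, each with a point over $p$. The first is the addition of a new coordinate $w_{r+1}$. The other two are given by the following lemmas. Each operation pulls $\A$ back into the new algebra, and preserves the scales and the towers.

\begin{lemma}\label{lem:insert}
Let $Z\in\sR$ be positive, infinite, and not comparable to any $X_j(p)$. One can add a free scale which takes the value $Z$ at a point over $p$.
\end{lemma}

\begin{proof}
Say $X_k\gg Z\gg X_{k+1}$, where $0\leq k\leq m$. Extend the flag by Remark \ref{rmk:flag}. The new domains project into the old ones. If $k=0$, repeat the first member of each tower, and if $k=m$, repeat the last. Expansions at the new stage consist of a single term.

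Let $0<k<m$. Mark the quantities for $X_k/Z$ and $Z/X_{k+1}$ by $+$ and $-$, so that $\gamma_k=\gamma_++\gamma_-$. Then $\lambda_k\gtrsim\lambda_-$. On $Z_k^\epsilon$ we have $\cos\arg Z\lesssim\tau|\gamma_+|$, so Lemma \ref{lem:geom}(c) gives $\lambda_k\Re X_{k+1}\gtrsim\lambda_+\Re Z$. Hence the old $\C_{k+1}$ lies in both new coefficient algebras. In a tower, insert the gluing \eqref{eq:glue} of $F^{(k)}$ and $F^{(k+1)}$. If $k$ is free, evaluate it at the form \eqref{eq:Pstar} of the new flag. The estimates following \eqref{eq:glue} show that this is again a tower.
\end{proof}

\begin{lemma}\label{lem:hyper}
Let $F\in\A$ be bounded, with $F^\circ(0)=0$ and $\partial F^\circ/\partial w_r(0)\neq0$. Then $\{F=0\}\subset U$ is the set of real points of a chart with the same flag and with coordinates $P,w_1,\dots,w_{r-1}$.
\end{lemma}

\begin{proof}
In this proof, primes refer to the new chart. We construct sections $\iota_i:D_i'\to D_i$ with $F^{(i)}\circ\iota_i=0$, and pull back the $b_j^{(i)}$ by them. The analytic implicit function theorem gives $\iota_{m+1}$.

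Given $\iota_{i+1}$, the set $D_i'$ is defined, and $(P_i,\iota_{i+1})$ maps it into $D_i$. On the image, $F^{(i)}=F^{(i)}-F^{(i+1)}$ is \emph{small}, meaning $(i+1)$-flat, and $O(e^{-c\Re X_i})$ on $L_i$. A small displacement changes each $\log X_j$, $j\geq i$, by $o(\cos\arg X_j)$, so it does not affect the inequalities defining $D_i$.

Now $\partial F^{(i)}/\partial w_r$ is infinitely close to a nonzero constant. So there is a unique small correction of $w_r$ which solves $F^{(i)}=0$. One finds it at real points by the intermediate value theorem, and continues it along vertical segments of arcs. The derivative of $w_r$ along them is infinitesimal, so (D1) persists. This defines $\iota_i$. By the same uniqueness at each stage, every real zero of $F$ lies in the image of $\iota_1$. Implicit differentiation shows that all derivatives of the correction are small, and that $\db\iota_i$ satisfies the same estimates as $\db F^{(i)}$. So composition with $\iota_i$ preserves all the required bounds.

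It remains to treat expansions. On $L_i'$, the points $\pi_i\iota_i$ and $\iota_{i+1}\pi_i'$ have the same free scales and the same $w_1,\dots,w_{r-1}$. Their last coordinates differ by some $y=O(e^{-c\Re X_i})$. For $g\in\C_{i+1}$, Taylor's formula gives the asymptotic series
\[
g\circ\pi_i\iota_i\ \simeq\ \sum_n\frac{y^n}{n!}\,(\partial_r^ng)\circ\iota_{i+1}\pi_i' .
\]
The difference $\xi_i\circ\iota_i-\xi_i'$ is zero, or is such a series without constant term. So every function with an expansion pulls back to a series in $y$ and the $e^{-a\xi_i'}$, with coefficients in $\C_{i+1}'$. In the equation $F^{(i)}\circ\iota_i=0$, the constant term vanishes. The coefficient of $y$ is $\partial_rF^{(i+1)}\circ\iota_{i+1}$, which is invertible by Lemma \ref{lem:alg}. Solving by iteration gives an expansion of $y$ with positive exponents. We substitute it in the other series.
\end{proof}

\section{Monomialization}\label{s:mono}

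\begin{theorem}\label{thm:mono}
Given a chart, a point $p\in U$, and finitely many elements of $\A$, there is a refinement at $p$ on which each of them is zero or normal. In particular, those which vanish at $p$ become identically zero.
\end{theorem}

\begin{proof}
Pass to a refinement with $r$ minimal. Let $G\in\A$ be bounded, with $G^\circ(0)=0$ and $dG^\circ(0)\neq0$. Then $G(p)\neq0$, by Lemma \ref{lem:hyper} and minimality. Write $-\log|G(p)|=\beta\cdot X+Z$, where $Z$ is finite or is not comparable to any scale. If $Z$ were infinite, we could add the scale $|Z|$ and restrict to $G=\pm e^{-\beta\cdot X-Z}$, which would lower $r$. Hence
\begin{equation}\label{eq:size}
G(p)\asymp e^{-\beta\cdot X(p)}\quad\text{for some }\beta>0.
\end{equation}
Whenever $\beta>0$ and $e^{\beta\cdot X}G$ is finite at $p$, with standard part $g_0$, we may add a coordinate $w'$ and restrict to $G=e^{-\beta\cdot X}(g_0+w')$. Call this a \textbf{shrinking}. It preserves $r$ and the flag, and keeps normal elements normal. From now on we only use shrinkings.

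For $i\geq1$, let $\hat\A_i$ be the separated completion of $\{F\in\A:F=O(e^{CX_i})\text{ on }U\}$ with respect to the subgroups $\{F=O(e^{-NX_i})\}$. Put $\hat\A_0=\A$, and read $O(e^{-NX_0})$ as $0$. Valuations, limits, orders, and the differential $dF=\sum\partial_kF\,dw_k$ extend to $\hat\A_i$.

A \textbf{system of rank $j$} consists of a subalgebra $\B\subset\hat\A_i$ and bounded elements $u_1,\dots,u_r\in\hat\A_i$, whose limits are coordinates at $0$, such that:
\begin{itemize}
\item $u_1,\dots,u_j\in\B$, and $d\B\subset\sum_{l\leq j}\B\,du_l$;
\item normal elements of $\B$ are invertible in $\B$;
\item for each $\alpha$ supported in the indices $\geq i$, $\B$ contains a normal element $q^\alpha$ of valuation $\alpha$.
\end{itemize}
Limits of bounded elements of $\B$ are then functions of $u_1^\circ,\dots,u_j^\circ$. After a shrinking, we replace $\B$ by its image with the normal elements inverted.

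\medskip\noindent\emph{Claim.} Given $F\in\B$ and $N$, there is a sequence of shrinkings, with $\beta$ supported in the indices $\geq i$, after which $F$ is normal or $O(e^{-NX_i})$. Moreover $\B$ again belongs to a system of rank $j$, with $u_{j+1},\dots,u_r$ unchanged.

\medskip
The theorem follows from the case $i=0$, $j=r$. We prove the claim by induction on $j$, and then on the order $k$ of $F$. If $j=0$, every nonzero element is normal. So let $j,k>0$. Dividing by some $q^\alpha$, assume that $F$ has valuation $0$. After a linear change of $u_1,\dots,u_j$, the limit $F^\circ$ has order $k$ on the $u_j^\circ$-axis. Put $\partial=\partial/\partial u_j$ and $G=\partial^{k-1}F$. Then $G$ can replace $u_j$ as a coordinate. Let $\partial_G=(\partial G)^{-1}\partial$.

Approximate $G$ by an element of $\A$, and use \eqref{eq:size}. There are two possibilities:
\begin{itemize}
\item[(i)] $i\geq1$ and $G(p)\ll e^{-\beta\cdot X}$, where $\beta\cdot X=(N+1)X_i$;
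\item[(ii)] $G(p)\asymp e^{-\beta\cdot X}$, where $\beta>0$ is supported in the indices $\geq i$.
\end{itemize}
Shrink accordingly. The new $j$-th coordinate is $G/q^\beta$ minus a constant. We still have a system, because $G\,d\log q^\beta$ has positive valuation.

Let $i'$ be the first index with $\beta_{i'}\neq0$. Let $\B'$ be the kernel of $\partial$ in the closure, in $\hat\A_{i'}$, of the elements of $\B$ which are $O(e^{CX_{i'}})$. For an element $f$ which had this size before the shrinking, the series
\[
\varpi(f)=\sum_n(-G)^n\partial_G^nf/n!
\]
converges to an element of $\B'$, since $G=O(e^{-cX_{i'}})$. The algebra $\B'$ contains $u_1,\dots,u_{j-1}$ and the normal elements $\varpi(q^\alpha)$. So it gives a system of rank $j-1$. Put $y=u_j-\varpi(u_j)$, which is $G$ times a normal element of valuation $0$. Taylor's formula gives, in $\hat\A_{i'}$,
\[
F=\sum_lF_l\,y^l,\qquad F_l=\varpi(\partial^lF)/l!\in\B' .
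\]
The $F_l$ are bounded, $F_k$ is normal of valuation $0$, and $F_{k-1}=0$ because $\varpi(G)=0$.

By induction on $j$, we make each of $F_0,\dots,F_{k-2}$ normal or $O(e^{-N'X_{i'}})$, with $N'$ large. Replace the resulting coordinates $u_1,\dots,u_{j-1}$ by close approximations in $\B$. The Jacobian of this change of coordinates is close to an invertible element, hence normal. So $\B$ again belongs to a system of rank $j$.

In case (i), $F=F_0+O(e^{-(N+1)X_i})$, and we are done. In case (ii), $y/q^\beta$ has limit $y_0+y'$, where $y_0\neq0$ is a constant and $y'$ can serve as the $j$-th coordinate. Up to a unit, the leading coefficient of $F$ is now
\[
\sum_{l\in J}f_l(u_1^\circ,\dots,u_{j-1}^\circ)\,(y_0+y')^l,
\]
where $\emptyset\neq J\subset\{0,\dots,k\}\setminus\{k-1\}$ and $f_l(0)\neq0$. A nonzero polynomial of degree at most $k$, without a term of degree $k-1$, has no nonzero root of multiplicity $k$. So the order of $F$ has dropped.
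\end{proof}

\section{Proofs of Theorems \ref{thm:finite} and \ref{thm:main}}\label{s:proofs}

Call $\ell\in\A$ \textbf{linear} if it is a real linear combination of dependent scales plus a bounded element. Then $e^{\ell}\in\A$ by Lemma \ref{lem:alg}. Suppose that $z_l=e^{\ell_l}$ are infinitesimal, with the $\ell_l$ linear. Then all prepared functions of $z$, and all phases, belong to $\A$.

\begin{proposition}\label{prop:member}
Let $I(z)$ be real analytic on $(0,\epsilon)^d$ and of the form \eqref{eq:prep}. Substitute $z_l=e^{\ell_l}$ as above. Suppose that all levels and phases in \eqref{eq:prep} and in its trees, and all the $\sigma$ in its denominators, become linear. Then $I(z)\in\A$.
\end{proposition}

\begin{proof}
A tower for $z_l$ is given by $z_l^{(i)}=\exp\ell_l^{(i)}$ if $\ell_l\lesssim X_i$, and $z_l^{(i)}=0$ otherwise. Each level $\Lambda\neq1$ is $\sim cX_j$ for a dependent $j$, and its variables satisfy $\ell_l\lesssim\log X_j$. For $i\leq j$, Lemma \ref{lem:geom} shows that $z^{(i)}$ maps $D_i$ into $\Omega_\Lambda$. By \eqref{eq:unique}, at $z^{(i)}$ the level $\Lambda$ and the phases of the $\Lambda$-factors agree with their linear expressions, up to $i$-flat terms. So these factors and their derivatives are $O(e^{C\Re X_j})$, and have expansions on $L_i$.

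It follows that all derivatives of a node $H$ of level $\Lambda\asymp X_j$ are $O(e^{C\Re X_j})$ at $z^{(i)}$, and for $i<j$ also within distance $O(e^{-c\Re X_i})$ of it. Indeed, use (T1) if $\cos\arg X_j\gtrsim1$; otherwise use (T2) and induction from the leaves.

We claim that if $\Lambda\lesssim X_i\lesssim\Lambda^+$, then each derivative of $H$, evaluated at $z^{(i)}$, has an expansion on $L_i$. We use descending induction on $i$, and induction from the leaves. If $\Lambda\asymp X_i$, apply (T2). Its error is $i$-flat, since $\Re X_i\ll|X_i|$ on $L_i$.

If $\Lambda\ll X_i$, apply Taylor's formula at $z^{(i+1)}\circ\pi_i$. The increment has an expansion with positive exponents, and the antiholomorphic terms are flat by (T1). So it suffices to see that the derivatives of $H$ at $z^{(i+1)}$ belong to $\C_{i+1}$. They are moderate by the previous paragraph, and have expansions by induction. For the condition on $\db$, write $\Lambda^+\asymp X_l$ with $l\leq i$ dependent. At $z^{(i+1)}$, either $\Lambda^+=\infty$, or $c_l$ is supported in the indices $>i$. In the latter case (D2) and (D3) give $|\Lambda^+|\gtrsim|X_i|\gtrsim\lambda_i\Re X_{i+1}$ on $\tilde D_i$. So (T1) gives the required estimate, and the claim follows.

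Next consider $(1-e^{2\pi\sqrt{-1}\sigma})^{-1}$, where $\sigma\asymp X_j$, and let $i\leq j$. On $L_i$ and on $Z_{i-1}^\epsilon$ we have $\Im\sigma\gtrsim\tau\gtrsim|X_i|^{-2}$, so this function is $i$-moderate there. On $L_j$ it is $1$ plus a flat function. For $i<j$, Taylor's formula gives its expansion as before. Hence $I(z)$ has an expansion on $L_1$. In the same way, it is holomorphic and $1$-moderate at each point of $D_1$ with $\tau\geq e^{-C\Re X_1}$.

At the remaining points, $\log z$ is within $1$-flat distance of a real point. About this point take polydiscs of radii $\asymp\varrho=|\Lambda_0|^{-2}$, with first axis in the direction $(1,\dots,1)$. In this direction each $\sigma$ has derivative $\asymp\sigma$, and it takes at most one integer value on the polydisc. So each possible polar divisor of \eqref{eq:prep} is a graph over the other coordinates, real over real points. Since $I$ is analytic at real points, there are no poles. The maximum principle, on a circle at distance $\gtrsim\varrho$ from these divisors, gives $I=O(e^{C\Re X_1})$. Cauchy's estimates bound the derivatives. Thus $I(z)\in\A$.
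\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Let $F\in\E_n^n$, and let $a\in\sR^n$ be a nonsingular zero of $F$. It suffices to show that $a$ is standard. In each integral \eqref{eq:E} occurring in $F$, write $h$ as a difference of positive functions, and adapt the exponents at $a$. Theorem \ref{thm:prep} gives a common frame $\varphi$ at $a$, in $d$ variables, in which each of these integrals has the form \eqref{eq:prep}. Suppose that $d>0$.

Consider the values at $a$ of the $\log z_l$ and of all the levels, phases and $\sigma$. Modulo finite numbers, their real span has a basis of positive elements with distinct orders of magnitude. Declare these dependent. Extend them to such a basis for the span which also contains their logarithms, and declare the new elements free. Remark \ref{rmk:flag} gives a flag. Represent each finite remainder as a standard constant plus a new coordinate $w_k$. This gives a chart, in which each dependent $b_j$ is a constant plus a coordinate, and a point $p$. Each of the given values is the value at $p$ of a linear element.

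In particular we obtain $z_l=e^{\ell_l}$ with $\varphi(z(p))=a$. Each level, phase or $\sigma$, evaluated at $z$, differs from a linear element by an element of $\A$ which vanishes at $p$. By Theorem \ref{thm:mono}, they all become linear on a refinement. Proposition \ref{prop:member} now shows that the components of $F(\varphi(z))$ belong to $\A$. They vanish at $p$, so they vanish identically on a further refinement.

Along the real arc through $p$ we have $\ell_1'\neq0$, because $\ell_1$ is linear and infinite. Since $\varphi$ is an immersion, $\varphi(z)$ traces a curve of zeros of $F$ with nonzero velocity at $a$. This contradicts nonsingularity. Hence $d=0$, and $a$ is standard.
\end{proof}

We use the following theorem of Lion \cite{Li}, whose o-minimality conclusion rests on Wilkie's theorem of the complement \cite{Wi}.

\begin{theorem}[\cite{Li}, \cite{Wi}]\label{thm:lion}
For each $n$, let $\mathcal F_n$ be an algebra of real analytic functions on $\RR^n$ which contains the affine functions. Suppose that the family is stable under partial derivatives, affine substitutions, and reciprocals of nowhere vanishing functions. Suppose also that each map $\RR^n\to\RR^n$ with components in $\mathcal F_n$ has finitely many nonsingular zeros. Then the expansion of the real field by all these functions is o-minimal.
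\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The functions in $\E_n$ are analytic. The $\E_n$ are stable under affine substitutions, and under products by Fubini's theorem. They are stable under derivatives because
\begin{equation}\label{eq:log}
\log f=\int_0^1\frac{f-1}{1+y(f-1)}\,dy .
\end{equation}
Let $\mathcal F_n$ consist of the quotients of elements of $\E_n$ with nowhere vanishing denominator. By Theorems \ref{thm:finite} and \ref{thm:lion}, these functions generate an o-minimal structure $\mathcal R$. Taking $n'=0$ in \eqref{eq:E}, and using analytic cell decomposition, we see that $\mathcal R$ expands $\Rae$.

Now let $f$ be an Euler--Mellin integrand on $A$. Decompose $A$ into analytic cells on which all the data are analytic and $f$ has constant sign. Cells whose fibers are not open contribute nothing. By subanalytic, analytic changes of variables, each remaining cell becomes $\RR^{n''}\times(0,1)^{n'}$.

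Consider the integral over $[\delta,1-\delta]^{n'}$, where $\delta\in(0,1/2)$ is a new parameter. Identify $(0,1/2)$ with $\RR$, and rescale the cube to $[0,1]^{n'}$. The function $g$ is now continuous and subanalytic on a closed set, so $|g|\leq R$ for a positive polynomial $R$ in the parameters. Then $e^g=(e^{g/R})^R$, and $e^{g/R}$ is subanalytic. Together with \eqref{eq:log}, this shows that the truncated integral belongs to $\E_{n''+1}$.

By monotone convergence, $f(x,\cdot)$ is integrable over the fiber of the cell exactly when the truncated integral has a finite limit as $\delta\to0$, and that limit is then the integral. Hence $\operatorname{Int}(f)$ and $I(f)$ are definable in $\mathcal R$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AK} K. Aomoto and M. Kita, \emph{Theory of hypergeometric functions}, Springer, 2011.
\bibitem{BM} E. Bierstone and P. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.
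\bibitem{CCRS} R. Cluckers, G. Comte, J.-P. Rolin and T. Servi, \emph{Mellin transforms of power-constructible functions}, arXiv:2304.04538.
\bibitem{CM} R. Cluckers and D. J. Miller, \emph{Stability under integration of sums of products of real globally subanalytic functions and their logarithms}, Duke Math. J. 156 (2011), 311--348.
\bibitem{CLR} G. Comte, J.-M. Lion and J.-P. Rolin, \emph{Nature log-analytique du volume des sous-analytiques}, Illinois J. Math. 44 (2000), 884--888.
\bibitem{De} J. Denef, \emph{On the evaluation of certain $p$-adic integrals}, S\'eminaire de th\'eorie des nombres, Paris 1983--84, Birkh\"auser, 1985.
\bibitem{DGS} M. R. Douglas, T. W. Grimm and L. Schlechter, \emph{The tameness of quantum field theory}, I and II, arXiv:2210.10057 and arXiv:2302.04275.
\bibitem{vdD} L. van den Dries, \emph{Re: Measures of semi algebraic sets}, FOM mailing list, 15 December 1997.
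\bibitem{DMM} L. van den Dries, A. Macintyre and D. Marker, \emph{Logarithmic-exponential power series}, J. London Math. Soc. 56 (1997), 417--434.
\bibitem{DS} L. van den Dries and P. Speissegger, \emph{The field of reals with multisummable series and the exponential function}, Proc. London Math. Soc. 81 (2000), 513--565.
\bibitem{GRV} T. W. Grimm, G. Ravazzini and M. van Vliet, \emph{Taming non-analyticities of QFT observables}, arXiv:2407.08815.
\bibitem{Hi} H. Hironaka, \emph{Introduction to real-analytic sets and real-analytic maps}, Pisa, 1973.
\bibitem{Il} Yu. Ilyashenko, \emph{Finiteness theorems for limit cycles}, Amer. Math. Soc., 1991.
\bibitem{Ka} T. Kaiser, \emph{First order tameness of measures}, Ann. Pure Appl. Logic 163 (2012), 1903--1927.
\bibitem{Li} J.-M. Lion, \emph{Finitude simple et structures o-minimales}, J. Symbolic Logic 67 (2002), 1616--1622.
\bibitem{LR} J.-M. Lion and J.-P. Rolin, \emph{Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier 47 (1997), 859--884.
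\bibitem{OAI} OpenAI, \emph{Uniform bounds for planar polynomial limit cycles}, preprint, September 2026.
\bibitem{RSS} J.-P. Rolin, T. Servi and P. Speissegger, \emph{Multisummability for generalized power series}, Canad. J. Math. 76 (2024).
\bibitem{RSW} J.-P. Rolin, P. Speissegger and A. J. Wilkie, \emph{Quasianalytic Denjoy--Carleman classes and o-minimality}, J. Amer. Math. Soc. 16 (2003), 751--777.
\bibitem{Sp} P. Speissegger, \emph{The Pfaffian closure of an o-minimal structure}, J. Reine Angew. Math. 508 (1999), 189--211.
\bibitem{Wi} A. J. Wilkie, \emph{A theorem of the complement and some new o-minimal structures}, Selecta Math. 5 (1999), 397--421.
\end{thebibliography}

\end{document}
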